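\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
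\newcommand{\bL}{\bar\Lambda}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[A Universal Variation of Gieseker Moduli Spaces]{A Universal Variation of Moduli Spaces\\ of Gieseker-Stable Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct one projective manifold, one Chern character of rank two, one determinant, and one half-open line segment in the ample cone with the following property: as the polarisation moves along the segment, every projective scheme over $\overline{\Q}$ appears as a union of connected components of the Gieseker moduli space. For twice this Chern character, and along the same segment, every blow-up of a projective manifold over $\overline{\Q}$ in a smooth centre appears as a wall-crossing. Hence every birational map between such manifolds factors into changes of polarisation in a single moduli problem. We also show that, in rank two, the maximal rationally connected quotients of the moduli components have dimension bounded independently of the polarisation on every surface, and that this fails on a threefold.
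\end{abstract}
\maketitle

Let $X$ be a projective manifold, and let $\cM_L(\tau)$ be the moduli space of sheaves of topological type $\tau$ that are Gieseker-semistable with respect to an ample class $L$. This paper is about the question of what the spaces $\cM_L(\tau)$ have in common when $X$ and $\tau$ are fixed and only $L$ varies.

Locally in $L$, the variation is well behaved. Over a compact subset of the ample cone the semistable torsion-free sheaves of type $\tau$ form a bounded family \cite{Schmitt, GT}. Any two of the moduli spaces are related by finitely many Thaddeus-flips. This was shown for surfaces by Matsuki and Wentworth \cite{MW}, and in general by Greb, Ross, and Toma \cite{GRTI, GRT}, who obtain any finite collection of the $\cM_L(\tau)$ as GIT quotients of one master space. One may therefore hope that the whole collection is governed by a finite amount of geometry attached to $(X,\tau)$, for instance that its singularities are restricted, or that its members are built from finitely many varieties by means of projective bundles.

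The strongest negative result known to us is due to Coskun and Huizenga \cite{CH}. Assuming the SHGH conjecture, they find a fixed rank two class on a very general blow-up of $\PP^2$ whose moduli spaces acquire arbitrarily many components of arbitrarily large dimension as $L$ approaches the boundary of the ample cone. In their description the new components are projective spaces. We prove, unconditionally, that in higher dimensions the components can be arbitrary.

The manifold $X$ in the following statements is defined over $\overline\Q$ and has dimension $14$. It comes with a topological type $\tau$ of rank two, a line bundle $D$, a segment of ample classes
\[L(s)=L_0+sL_1,\qquad 0\le s<s_\infty:=\tfrac{\sqrt5-1}{2},\]
where $L_0$ and $L_1$ are rational, and a sequence of rational numbers $s_m\to s_\infty$. All these data are chosen once and for all. We write $\cM_s(\tau):=\cM_{L(s)}(\tau)$, and $\cM_s(\tau,D)$ for the fibre of the determinant morphism over $D$.

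\begin{theorem*}[Universality of the moduli spaces, Theorem \ref{thm:spaces} and Corollary \ref{cor:det}]
Let $Z$ be a projective scheme over $\overline\Q$. For all $m\gg0$, the scheme $Z$ is isomorphic to a union of connected components of $\cM_{s_m}(\tau,D)$ that consists of slope-stable sheaves.
\end{theorem*}

The isomorphism is one of schemes, nilpotents included. Since the moduli spaces are themselves projective over $\overline\Q$, the class of schemes in the theorem cannot be enlarged. Our second result concerns the transformations between the moduli spaces.

\begin{theorem*}[Universality of wall-crossing, Theorem \ref{thm:walls} and Corollary \ref{cor:det}]
Let $Z$ be a projective scheme over $\overline\Q$ and $Y\subset Z$ a regularly embedded closed subscheme. For all $m\gg0$, when $s$ increases through $s_m$, a union of connected components of $\cM_s(2\tau,D^2)$ isomorphic to $\Bl_YZ$ is replaced by one isomorphic to $Z$. The sheaves of these families that stay stable are exactly those parametrised by $Z\setminus Y$.
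\end{theorem*}

Together with weak factorisation \cite{AKMW}, this gives a converse to the Mumford-Thaddeus principle inside a single moduli problem.

\begin{corollary*}[Birational maps from change of polarisation]
Every birational map between projective manifolds over $\overline\Q$ is a composition of isomorphisms and of wall-crossing maps between connected components of the spaces $\cM_s(2\tau,D^2)$.
\end{corollary*}

We explain why these statements do not follow from Murphy's law. Vakil \cite{Vakil} showed that every singularity type occurs on some moduli space of stable sheaves, and there are related results for Hilbert and Quot schemes of points \cite{Erman, Jelisiejew, Schmiermann} and for quiver Grassmannians \cite{Reineke, Hille}. In all of them, a more complicated scheme requires larger discrete invariants: the ambient dimension, the rank, the degree, or the length has to grow. In our situation none of these may change.

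The new step is a way of trading length for a change of polarisation. On the product $S$ of an elliptic curve with itself there is a rank two bundle $E_0$ whose Chern character is, up to twists, invariant under $SL_2(\Z)$. On $S\times\PP^9$ we perform a large number of elementary modifications of $E_0$ along a hyperplane. The multiplicities can be chosen so that an element of $SL_2(\Z)$ carries the resulting Chern character back to a fixed one, and this remains true after we pass to a subsheaf of very large colength along a fibre $S\times\{o\}$. The element of $SL_2(\Z)$ moves the polarisations for which the sheaf is stable towards the boundary of the ample cone. In the large colength we store the equations of $Z$. Finally, we twist the construction by a flat principal bundle, which removes all deformations that are not equivariant.

Several classical ideas enter. The stability argument is of the kind used for suitable polarisations on fibrations \cite{Friedman}, and Chern characters are adjusted by means of lexsegment ideals, cf.~\cite{Gotzmann}. Reading a multigraded submodule as a configuration of subspaces is the idea behind \cite{Schmiermann}, where the rank is unbounded, and the passage from projective schemes to linear algebra is that of \cite{Reineke, Hille}.

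Our sheaves are not locally free, we do not describe the remaining components of the moduli spaces, and we do not know the least dimension in which the two theorems can hold. In Section \ref{sec:low} we show that the first one cannot hold in rank two on a surface, and that the obstruction responsible for this disappears in dimension three.

\subsubsection*{Global Assumption}
The ground field is $k=\overline\Q$. The topological type of a sheaf on a manifold is recorded by its Chern character in the ring of rational cycles modulo algebraic equivalence.

\section{Preliminaries on the base manifold and on equivariant sheaves}\label{sec:prelim}

\subsection{The base manifold}
Let $C$ be an elliptic curve, $S=C\times C$, and $\iota=-1\colon S\to S$. Let $B=\PP^9$, with homogeneous coordinates $x_0,\dots,x_7,y_1,y_2$. The torus $\TT=\Gm^8$ acts on $B$ by scaling $x_0,\dots,x_7$, and the dihedral group $G$ of order eight acts by signed permutations of $y_1,y_2$. Thus the linearly reductive group
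\[\Gamma:=\TT\times G\times\langle\iota\rangle\quad\text{acts on}\quad T:=S\times B.\]
Here $\iota$ acts trivially on $B$, and $\TT\times G$ acts trivially on $S$. We put $H=\{x_0=0\}\subset B$.

The group $\Pic^0(C)(k)$ has infinite rank \cite{FJ}. Choose eight $\Z$-linearly independent elements in it, and let $\cP_C\to C$ be the corresponding principal $\TT$-bundle. By \cite{Serre} there is a smooth complete intersection surface $\Sigma$ on which $G\times\langle\iota\rangle$ acts freely. Then $\Gamma$ acts freely on $\cP=\cP_C\times\Sigma$, and we define
\[X:=(\cP\times T)/\Gamma,\qquad \widetilde B:=\bigl((\cP_C\times B)/\TT\bigr)\times\Sigma,\qquad\widetilde X:=S\times\widetilde B.\]
The first factor of $\widetilde B$ is a $\PP^9$-bundle over $C$, and $X$ is the quotient of $\widetilde X$ by a free action of $G\times\langle\iota\rangle$. So $X$ is a connected projective manifold of dimension $14$. We denote by $\widetilde H\subset\widetilde B$ the divisor induced by $H$.

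\subsection{From equivariant sheaves to sheaves on $X$}\label{sec:transfer}
A $\Gamma$-equivariant coherent sheaf $E$ on $T$ induces a sheaf $E_X$ on $X$. This construction is exact and preserves flat families. A non-trivial character of $\TT$ induces the pull-back of a non-torsion element of $\Pic^0(C)$. Such a line bundle on $C$ has no cohomology, and $H^1(\Sigma,\cO)=0$. Hence $H^0(\cP,\cO)=k$ and $H^1(\cP,\cO)=H^1(C,\cO)$, with trivial action of $\Gamma$. By descent and the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
\Ext^i_X(E_X,E_X)=\bigoplus\nolimits_{a+b=i}\bigl(H^a(\cP,\cO)\otimes\Ext^b_T(E,E)\bigr)^\Gamma.
\end{equation}
Since $\iota$ acts by $-1$ on $H^1(S,\cO)$, the case $E=\cO_T$ shows that $\Pic^0(X)$ is the image of $\Pic^0(C)$.

We write $\Def$ for functors of deformations over local Artinian $k$-algebras, and $\Def^\Gamma$ for equivariant deformations. At a stable point $[F]$, the completed local ring of the Gieseker moduli space pro-represents $\Def(F)$, see \cite[Theorem 4.5.1]{HL}.

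\begin{lemma}\label{lem:transfer}
If $E_X$ is simple, then the morphism
\[\Def^\Gamma(E)\times\Def(\cO_C)\to\Def(E_X),\qquad(\cE,\mathcal N)\mapsto\cE_X\otimes\mathcal N,\]
is smooth, and it is bijective on tangent spaces.
\end{lemma}
\begin{proof}
As $\Gamma$ is linearly reductive, $\Def^\Gamma(E)$ has tangent space $\Ext^1_T(E,E)^\Gamma$ and obstruction space $\Ext^2_T(E,E)^\Gamma$. The functor $\Def(\cO_C)$ is unobstructed. By \eqref{eq:kunneth} we have $\End_T(E)^\Gamma=k$ and
\[\Ext^1_X(E_X,E_X)=\Ext^1_T(E,E)^\Gamma\oplus H^1(C,\cO),\]
and $\Ext^2_T(E,E)^\Gamma\to\Ext^2_X(E_X,E_X)$ is injective. So the morphism is bijective on tangent spaces and injective on obstruction spaces.
\end{proof}

Topological types on $X$ may be computed after pulling back to the finite \'etale cover $\widetilde X$. We write $K(B)=\Z[t]/(t^{10})$, where $t=[\cO_H]$. This ring is obtained from the $\TT$-equivariant Grothendieck ring of $B$ by setting all characters equal to $1$, and characters induce algebraically trivial line bundles on $\widetilde B$. Therefore the topological type of the sheaf on $\widetilde B$ induced by a $\TT$-equivariant sheaf on $B$ depends only on the class of the latter in $K(B)$. We use the letter $t$ also for $\ch(\cO_{\widetilde H})$.

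\subsection{A rigid chain of sheaves on $S$}
Let $\theta_{\alpha,\beta}$ be the class of the divisor $\{\alpha u+\beta v=0\}$ in $S$, where $(u,v)\in C\times C$. Put $f_1=\theta_{1,0}$, $f_2=\theta_{0,1}$, and $\eta=\theta_{1,1}-f_1-f_2$. Then
\[f_i^2=f_i\eta=0,\qquad f_1f_2=1,\qquad\eta^2=-2,\qquad\theta_{\alpha,\beta}=\alpha^2f_1+\beta^2f_2+\alpha\beta\eta.\]
We identify $af_1+bf_2+c\eta$ with the quadratic form $au^2+2cuv+bv^2$. Pull-back by an element of $SL_2(\Z)$ then becomes substitution, and a class is ample if and only if the form is positive definite. We shall use the ample class
\[\ell_*:=2f_1+3f_2-\eta=f_1+2f_2+\theta_{1,-1},\qquad\ell_*^2=10,\qquad\eta\,\ell_*=2.\]

Let $P$ be the normalised Poincar\'e bundle with $c_1(P)=\eta$. It is symmetric, and $P^{\pm1}$ has one-dimensional $H^1$ and no other cohomology. We linearise $P$ so that $\iota$ acts trivially on $H^1(P^{-1})$, and obtain an $\iota$-equivariant non-split extension
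\[0\to P^{-1}\to E_0\to\cO_S\to0,\qquad\ch(E_0)=2-\eta-\pt=e^{-\eta/2}\bigl(2-\tfrac12\pt\bigr).\]
Let $c\in C$ have order two, and put $C_1=\{c\}\times C$ and $C_2=C\times\{c\}$. The restrictions $P|_{C_i}$ are non-trivial of degree zero. In particular $P|_{C_1}$ does not descend to $C_1/\iota=\PP^1$, so there is a fixed point $p\in C_1$ at which $\iota$ acts by $-1$ on the fibre of $P$. Set
\[S_0=\emptyset,\quad S_1=\{p\},\quad S_2=C_1,\quad S_3=C_1\cup C_2,\quad S_4=S,\qquad K_j:=\ker(E_0\to\cO_{S_j}).\]
This gives a chain $E_0=K_0\supset K_1\supset\dots\supset K_4=P^{-1}\supset K_5:=0$.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item If a line bundle $N$ has a non-zero map to $E_0$, then $N\ell_*\le-2$. For each $\epsilon>0$ there is a neighbourhood of $\ell_*$ on which $N\ell\le-2+\epsilon$ for all such $N$.
\item $\End(E_0)=k$ and $\Ext^1(E_0,E_0)^\iota=0$.
\item $\Hom(K_j,E_0/K_j)^\iota=0$ for all $j$.
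\end{enumerate}
\end{lemma}
\begin{proof}
(1) Either $N\subset P^{-1}$, so that $N\ell\le-\eta\ell$ for ample $\ell$, or $N=\cO(-\Delta)$ for an effective divisor $\Delta\ne0$. An irreducible curve has degree zero on at most one of the nef classes $f_1,f_2,\theta_{1,-1}$, so $\Delta\ell_*\ge2$. The second statement follows because $\ell-(1-\epsilon/2)\ell_*$ is ample for $\ell$ near $\ell_*$.

(2) By (1), the bundle $E_0$ is stable, hence simple. Let $\chi^\iota$ denote the Euler characteristic of the invariant part of cohomology. The canonical bundle of $S$ is equivariantly trivial. By Serre duality, $\chi^\iota(\cO)=2$ and $\chi^\iota(P^{\pm1})=-1$, so $\chi^\iota(E_0^\vee\otimes E_0)=2$. The groups $\End(E_0)^\iota$ and $\Ext^2(E_0,E_0)^\iota$ are both one-dimensional, and the claim follows.

(3) We may assume $1\le j\le4$. As $K_j$ is an extension of $\cI_{S_j}$ by $P^{-1}$, it suffices to show that $H^0(P|_{S_j})$ and $\Hom(\cI_{S_j},\cO_{S_j})$ have no invariants. The first space is zero for $j\ge2$, and $\iota$ acts on it by $-1$ for $j=1$. The second is $T_pS$ for $j=1$, is $T_cC$ for $j=2$, and is zero for $j=4$. For $j=3$ it embeds in $H^1(S,\cO)$, since $h^0(\cO(S_3))=1$. On each of these spaces $\iota$ acts by $-1$.
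\end{proof}

\subsection{Monomial sheaves on $B$}\label{sec:monomial}
For a homogeneous coordinate $w$ put $B_w=\{w\ne0\}$. Let $\cK=\bigcup_a\cO(aH)$ be the direct image of the structure sheaf of $B_{x_0}$. Let $o\in H$ be the point at which only $x_1$ is non-zero. On $B_{x_1}$ we set $x_1=1$ and write $z_i=x_{i+1}$, so that $H\cap B_{x_1}$ has the coordinate ring
\[R:=k[z_1,\dots,z_6,y_1,y_2].\]

Given positive integers $n_1,\dots,n_8$, put $\mu_i=x_1^{n_1}\cdots x_i^{n_i}$. Let $W'\subset H$ be the subscheme of $B$ with ideal
\[(x_0,\ \mu_1x_1,\ \mu_2x_2,\ \dots,\ \mu_6x_6,\ \mu_7),\]
and let $W''\subset H$ be the subscheme of length $n_8$ at $o$ with ideal $(z_1,\dots,z_5,z_6^{n_8},y_1,y_2)\subset R$. These subschemes are disjoint and $\Gamma$-invariant. For $a\in\Z$ we consider the subsheaves
\[J:=\cI_{W'\sqcup W''}(-aH)\ \subset\ J^+:=\cI_{W'}(-aH)\ \subset\ \cK.\]
Both lie between $\cO(-(a+1)H)$ and $\cO(-aH)$.

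\begin{lemma}\label{lem:lex}
Fix $\varepsilon\in\Z$. There are integer-valued polynomials $n_i(a)$, $1\le i\le8$, of degree $2^i$ and with positive leading coefficient, such that for $|a|\gg0$ the corresponding sheaves $J(a,\varepsilon)$ and $J^+(a,\varepsilon)$ have the classes
\[[J(a,\varepsilon)]=1-at+\varepsilon t^7,\qquad[J^+(a,\varepsilon)]=1-at+\varepsilon t^7+n_8(a)t^9\qquad\text{in }K(B).\]
\end{lemma}
\begin{proof}
Put $N_i=n_1+\dots+n_i$, $N_0=0$, and $\mu_0=1$. The sheaf $\cO_{W'}$ has a filtration whose factors are generated by the monomials $\mu_{i-1}x_i^l$, with $1\le i\le7$ and $0\le l<n_i$. Such a factor has annihilator $(x_0,\dots,x_i)$, hence class $t^{i+1}(1-t)^{N_{i-1}+l}$. Summing, and using $t^{10}=0$, we get
\[[\cO_{W'\sqcup W''}]=\sum\nolimits_{i=1}^8t^i\bigl((1-t)^{N_{i-1}}-(1-t)^{N_i}\bigr).\]
We want this to equal
\[1-(1-at+\varepsilon t^7)(1-t)^{-a}=\sum\nolimits_{c=1}^8w_c(a)t^{c+1}.\]
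Here $w_c$ is integer-valued of degree at most $c+1$, and $w_1=\binom a2$. Comparing coefficients gives the recursion
\[n_c=w_c+\sum\nolimits_{j=1}^{c-1}(-1)^{j-1}\left(\binom{N_{c-j}}{j+1}-\binom{N_{c-j-1}}{j+1}\right).\]
So $n_1=\binom a2$. For $c\ge2$, the term $\binom{N_{c-1}}2$ has degree $2^c$ and positive leading coefficient by induction. All other terms have smaller degree, because $j+1<2^j$ for $j\ge2$.
\end{proof}

\subsection{The segment of polarisations}\label{sec:segment}
The class $\ell(s):=(1-s)f_1+f_2-s\eta$ has square $2(1-s-s^2)$ and is ample for $0\le s<s_\infty$. For $m\ge1$ consider the automorphism
\[\varphi=\varphi_m:=\begin{pmatrix}2&1\\1&1\end{pmatrix}^m\]
of $S$, and let $(\alpha,\beta)$ be its first row. Then $0<\beta<\alpha\le2\beta$, we have $\alpha\to\infty$ as $m\to\infty$, and $\varphi_*\theta_{\alpha,\beta}=f_1$. As $\varphi$ commutes with $\iota$, it also acts on $X$.

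The plane $\{af_1+bf_2+c\eta:a=b+c\}$ is preserved by $\varphi$ and contains $\ell_*$ and all the $\ell(s)$. Since $\ell(s)f_1=1$, we can write
\begin{equation}\label{eq:sm}
\varphi_*\ell_*=\rho\,\ell(s_m),\qquad\rho=\ell_*\theta_{\alpha,\beta}=3\alpha^2+2\alpha\beta+2\beta^2,
\end{equation}
with $s_m\in\Q$. We have $2\rho s_m=\ell_*\cdot\varphi^*\eta>0$, because $\varphi^*\eta$ is a positive combination of $f_1,f_2,\eta$. Moreover $\ell(s_m)^2=10/\rho^2$. Thus $0<s_m<s_\infty$ and $s_m\to s_\infty$.

\begin{lemma}\label{lem:stable}
Let $V$ be a projective manifold of dimension $b$, let $H_V$ be an effective divisor on it, and let $h$ be an ample class with $5b\,H_Vh^{b-1}<h^b$. Let $E\subset E_0\boxtimes\cO(\alpha\beta H_V)$ be a rank two subsheaf on $S\times V$ with $c_1(E)\equiv-\eta$. Then $\varphi_*E$ is slope-stable with respect to $\ell(s)+h$ for all $s$ in a neighbourhood of $s_m$ that does not depend on $E$.
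\end{lemma}
\begin{proof}
Up to a positive factor, the degree of a line bundle $N$ with respect to $\ell+h$ is
\[2\,\frac{N|_S\cdot\ell}{\ell^2}+b\,\frac{N|_V\cdot h^{b-1}}{h^b},\]
where $N|_S$ and $N|_V$ are the restrictions to fibres of the two projections. Take $\ell=\varphi^*\ell(s_m)=\ell_*/\rho$. In this normalisation $E$ has slope $-\rho/5$. Let $N$ be the reflexive hull of a rank one subsheaf of $E$. Restricting the map $N\to E_0\boxtimes\cO(\alpha\beta H_V)$ to general fibres gives $N|_S\cdot\ell_*\le-2$ and $N|_V\cdot h^{b-1}\le\alpha\beta H_Vh^{b-1}$. So the degree of $N$ is at most $-2\rho/5+\alpha\beta/5$, which is less than $-\rho/5$. By Lemma \ref{lem:chain}(1), this estimate persists uniformly in $N$ for $s$ near $s_m$.
\end{proof}

We fix an integral ample class $h$ on $\widetilde B$ that is invariant under $G\times\langle\iota\rangle$ and so large that $60\widetilde Hh^{11}<h^{12}$. We let $L(s)$ be the class on $X$ whose pull-back to $\widetilde X$ is $\ell(s)+h$.

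\section{Invariant Quot schemes}\label{sec:quot}

\subsection{Setup}
The action of $\TT$ on $R$ amounts to the grading by the $z$-degree in $\Z^6$ together with the total $y$-degree in $\Z$. Let $r\in\{1,2\}$, and let $\kappa$ be a positive integer. We consider the free module
\[R^{(r)}=\bigoplus\nolimits_{i=1}^rRe_i,\]
whose generators are $G$-invariant, have $y$-degree zero, and have the $z$-degrees
\[\deg e_1=0,\qquad\deg e_2=(\kappa,-\kappa,\kappa,-\kappa,0,0).\]
The \emph{type} of a finite-dimensional graded representation of $G$ is its isomorphism class.

\begin{definition}
An \emph{invariant Quot scheme} of $R^{(r)}$ is the projective scheme $Q$ parametrising the graded $G$-stable submodules $I\subset R^{(r)}$ whose quotient is finite-dimensional of a given type, cf.~\cite{HS, AB}. The dimension of the quotient is the \emph{colength} of $Q$. For $I\in Q$ we let $c_i(I)$ be the colength of $I\cap Re_i$ in $Re_i$.
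\end{definition}

For $r=2$, the group $\Gm$ acts on $Q$ by rescaling $e_2$.

\subsection{The main technical result}

\begin{proposition}[Universality of invariant Quot schemes]\label{prop:main}
Let $Z\ne\emptyset$ be a projective scheme defined over $\Q$, and let $Y\subset Z$ be a regularly embedded closed subscheme defined over $\Q$. There is a constant $c$ such that the following holds for all $\kappa\ge1$ and all integers $d_1,d_2\ge c\kappa^6$.
\begin{enumerate}
\item $Z$ is isomorphic to an invariant Quot scheme of $R^{(1)}$ of colength $d_1$.
\item There is an invariant Quot scheme of $R^{(2)}$ of colength $d_1+d_2$ that contains $\Gm$-invariant open subschemes $\Omega_1$ and $\Omega_2$, which are $\Gm$-torsors over $Z$ and over $\Bl_YZ$, respectively. Both torsors restrict to the same torsor $\Omega_1\cap\Omega_2$ over $Z\setminus Y$. For $I\in\Omega_1\cup\Omega_2$ and $i=1,2$ we have $c_i(I)\ge d_i$, with strict inequality if and only if $I\in\Omega_i$.
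\end{enumerate}
\end{proposition}

\section{Proof of the main technical result}

The variables $z_i$ and $y_i$ play different roles. The first serve to impose an arbitrary system of inclusions between submodules over $k[y_1,y_2]$, and the second to produce a projective frame that does not deform. Once a frame is available, inclusions of subspaces can express arbitrary equations over $\Q$.

\subsection{Configuration schemes}
Let $\Lambda=k[y_1,y_2]$ and $\fm=(y_1,y_2)$. For an integer $g\ge2$ put $\bL=\Lambda/\fm^{4g+1}$. A \emph{configuration scheme} parametrises tuples $U_1,\dots,U_n$ of graded $G$-stable submodules of $\bigoplus_{i\le r}\bL e_i$ of prescribed types, subject to a given list of inclusions among them and the constant submodules $\bL e_i$. We call the $U_j$ its \emph{members}. In families the members are subbundles, so a configuration scheme is a closed subscheme of a product of Grassmannians. We shall often use that an inclusion between subbundles of the same rank is an equality.

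\begin{lemma}\label{lem:grid}
For every configuration scheme there are a constant $c'$ and positive integers $m_j$ with the following property. For all $\kappa\ge1$ and all integers $\gamma_i\ge c'\kappa^6$, $1\le i\le r$, the configuration scheme is isomorphic to an invariant Quot scheme of $R^{(r)}$ of colength $\sum_i\gamma_i-\sum_jm_j\dim U_j$, on which
\[c_i(I)=\gamma_i-\sum\nolimits_jm_j\dim(U_j\cap\bL e_i).\]
For $r=2$ the isomorphism is $\Gm$-equivariant.
\end{lemma}
\begin{proof}
We add the constant submodules to the list of members. For $r=1$ the module $\bL e_1$ is determined by its type. For $r=2$ we number the members so that $U_1=\bL e_1$ and $U_n=\bL e_2$, and these two equalities will have to be imposed separately.

All our submodules will contain $\fm^{4g+1}R^{(r)}$, and we work modulo this submodule. The part of $z$-degree $\nu\in\Z^6$ is then identified with the sum of those $\bL e_i$ for which $\nu\ge\deg e_i$ coordinatewise, and multiplication by each variable $z_l$ becomes the inclusion. So $I$ is an increasing family of graded $G$-stable $\bL$-submodules $I_\nu$.

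Consider the graph with vertices $(i,j,l)$, where $1\le i,j\le n$ and $l\in\{0,1\}$. Give the vertex $(i,j,0)$ the label $i$ and the vertex $(i,j,1)$ the label $j$. The edges are
\begin{itemize}
\item from $(i,j,0)$ to $(i,j+1,0)$, with label $i$;
\item from $(i,j,1)$ to $(i+1,j,1)$, with label $j$;
\item from $(i,j,0)$ to $(i,j,1)$, with label $j$, whenever $i=j$ or $U_i\subset U_j$ is on the list.
\end{itemize}
If $r=2$, we add a vertex $(0,1,0)$ and an edge joining it to $(1,1,0)$, both with label $1$. We also add a vertex $(n+1,1,0)$ and an edge joining it to $(n,1,0)$, both with label $n$.

Place the vertex $(i,j,l)$ at the lattice point
\[(\kappa-1+i,\ n-i,\ \kappa+j,\ n-j,\ l,\ 1-l)\in\Z^6,\]
and place each edge at the coordinatewise maximum of its two ends. The vertices have coordinate sum $N:=2\kappa+2n$, and the edges have coordinate sum $N+1$. The sums $\nu_1+\nu_2$, $\nu_3+\nu_4$, and $\nu_5+\nu_6$ are the same for all vertices. It follows that the only vertices below an edge are its two ends; in particular, distinct edges are placed at distinct points. For $r=2$ both summands $\bL e_i$ are present at all labelled points, except that only $\bL e_1$ is present at $(0,1,0)$ and only $\bL e_2$ at $(n+1,1,0)$.

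We now prescribe the type of $I_\nu$. At a point with label $j$ it is the type of $U_j$. At an unlabelled point we require $I_\nu$ to be zero if the coordinate sum is at most $N$, and to be everything otherwise. The only non-trivial conditions for the family to be increasing are that the submodule at each edge contains those at its ends. The part of the graph with label $j$ is connected, so all its points carry the same submodule $U_j$. The edges of the third kind with $i\ne j$ impose the listed inclusions, and the two additional vertices impose $U_1=\bL e_1$ and $U_n=\bL e_2$. This argument is valid over any base and identifies the two functors. The formulas for the colengths hold with $m_j$ the number of points with label $j$, and with certain integers $\gamma_i=O(\kappa^6)$.

It remains to increase $\gamma_1$ and $\gamma_2$ by arbitrary amounts $p_1,p_2\ge0$. For this we remove from $I$ the monomials $z_2^le_1$ with $N<l\le N+p_1$, and the monomials $z_1^le_2$ with $N<l\le N+p_2$. Their $z$-degrees are unlabelled, and only one summand is present in these degrees and below them. Their proper divisors either have been removed as well or did not lie in $I$. So no new condition arises.
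\end{proof}

\subsection{Proving the first statement of Proposition \ref{prop:main}}
In this subsection all members lie in one summand $\bL e_i$, which we identify with $\bL$. We say that a member can be \emph{adjoined} if, by adding it along with further members and inclusions, we obtain an isomorphic configuration scheme. Let $W=\Lambda_{4g}^G$, with its natural $\Q$-structure. Every subspace of $W$ is a submodule of $\bL$.

\begin{lemma}\label{lem:constant}
Every constant subspace of $W$ that is defined over $\Q$ can be adjoined.
\end{lemma}
\begin{proof}
The quadrics $q_0=y_1^2+y_2^2$, $q_1=2y_1y_2$, and $q_2=y_1^2-y_2^2$ form a basis of $\Lambda_2$. They are eigenvectors of $G$ with distinct characters $\chi_0,\chi_1,\chi_2$, and $q_0^2=q_1^2+q_2^2$. For $j=1$ as well as for $j=2$, the space $W$ consists of the forms of degree $g$ in $q_0^2$ and $q_j^2$.

Let $\lambda$ be a line in the eigenspace $\Lambda_{d,\chi}$ of a character $\chi$. A family of submodules of the same type as $\bL\lambda$ contains the subbundle generated by its part of degree $d$, and is equal to it. So lines in $\Lambda_{d,\chi}$ may be used as members. For a line $\lambda'\subset\Lambda_{d+2,\chi\chi_j}$, the inclusion $\bL\lambda'\subset\bL\lambda$ is equivalent to $\lambda'=q_j\lambda$, since the $\chi_j$ are distinct.

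Fix $j\in\{1,2\}$. Using this observation twice, we can introduce lines $\lambda_0,\dots,\lambda_g\subset W$ and $\lambda'_0,\dots,\lambda'_{g-1}\subset\Lambda^G_{4g-4}$ subject to
\[\lambda_i=q_0^2\lambda'_i,\qquad\lambda_{i+1}=q_j^2\lambda'_i.\]
Over a local $k$-algebra $A$, suitable generators $w_i$ of the $\lambda_i$ then satisfy $q_j^2w_i=q_0^2w_{i+1}$. Hence $q_j^{2g}w_0=q_0^{2g}w_g$ in the polynomial ring $A[q_0^2,q_j^2]$. Comparing monomials shows that $w_0$ is a multiple of $q_0^{2g}$. So the only solution is the constant one, with $\lambda_i$ spanned by $q_j^{2i}q_0^{2(g-i)}$.

We can therefore adjoin the lines spanned by $q_1^{2i}q_0^{2(g-i)}$, $0\le i\le g$, and by $q_2^{2g}=(q_0^2-q_1^2)^g$. They form a projective frame of $W$ defined over $\Q$. The sum and the intersection of two constant members can be adjoined, since each is determined by its dimension and two inclusions. As $\dim W\ge3$, von Staudt's constructions produce every rational subspace from the frame by finitely many sums and intersections.
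\end{proof}

\begin{lemma}\label{lem:Z}
Let $V''$ be a finite-dimensional vector space, and let finitely many subbundles of $V''\otimes\cO_Z$ of constant rank be given, everything being defined over $\Q$. For $g\gg0$ there are a rational embedding $V''\subset W$ and a configuration scheme isomorphic to $Z$ that has these subbundles among its members.
\end{lemma}
\begin{proof}
Let $V_1,V_2\subset W$ be rational subspaces with $V_1\cap V_2=0$, let $\psi\colon V_1\to V_2$ be a linear map defined over $\Q$, and let $U_1\subset V_1$ and $U_2\subset V_2$ be members. We can impose the condition $\psi(U_1)\subset U_2$ as follows. Adjoin the graph of $\psi$, and add a member of dimension $\dim U_2+\dim V_1$ containing the graph, $U_2$, and $U_1$. This member has to be the direct sum of the first two, and that sum contains $U_1$ exactly when $\psi(U_1)\subset U_2$.

Take a sufficiently high power $\mathcal H$ of an ample line bundle on $Z$ defined over $\Q$, and put $V=H^0(\mathcal H)^\vee$. Then $Z$ is cut out scheme-theoretically by quadrics in the space $\PP(V)$ of lines in $V$, and $\cU\otimes\mathcal H$ is globally generated for each given subbundle $\cU$. Let $M\subset V\otimes V$ be the space of symmetric tensors annihilated by the quadrics, and let $\psi_i\colon M\to V$ be the contractions with a basis of $V^\vee$. Embed $M\oplus V\oplus V''$ rationally in $W$.

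Consider lines $\lambda\subset V$ and $\lambda'\subset M$ with $\psi_i(\lambda')\subset\lambda$ for all $i$. Over a local ring, if $v$ generates $\lambda$, then a generator of $\lambda'$ is a symmetric tensor in $V\otimes v$. It is therefore a unit multiple of $v\otimes v$, and this tensor lies in $M$ exactly when $\lambda$ is a point of $Z$. Hence this configuration scheme is $Z$.

Finally, generating sections of $\cU\otimes\mathcal H$ are linear maps $\psi'_j\colon V\to V''$ with $\sum_j\psi'_j(\lambda)=\cU$. A member of the same rank as $\cU$ that lies in $V''$ and contains all $\psi'_j(\lambda)$ equals $\cU$. So $\cU$ can be adjoined.
\end{proof}

Proposition \ref{prop:main}(1) follows from Lemmas \ref{lem:grid} and \ref{lem:Z}.

\subsection{Proving the second statement of Proposition \ref{prop:main}}
The following choices are made over $\Q$. Take a line subbundle $\cL\subset V_0\otimes\cO_Z$ of a trivial bundle such that $\cI_Y\otimes\cL^{-1}$ is globally generated, and a presentation
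\[\mathcal F^\vee\to V'^{\vee}\otimes\cO_Z\to\cI_Y\otimes\cL^{-1}\to0,\]
where $\mathcal F$ is a globally generated vector bundle. Dualising gives a map $\sigma\colon\cL\to V'\otimes\cO_Z$ with zero scheme $Y$, and a linear map $\psi\colon V'\to V_1:=H^0(\mathcal F)$. Let $\cU\subset(V'\oplus V_1)\otimes\cO_Z$ be the direct sum of the graph of $\psi$ and the kernel of $V_1\otimes\cO_Z\to\mathcal F$. Then, as schemes,
\[\mathbb V:=\operatorname{Spec}\Sym(\cI_Y\otimes\cL^{-1})=\{(z,a)\in Z\times V':a\in\cU_z\}.\]
The map $\sigma$ takes values in $\mathbb V$. Since $Y$ is regularly embedded, the projectivisation of $\mathbb V$ is $\Bl_YZ$.

Apply Lemma \ref{lem:Z} in the summand $\bL e_1$ to $V''=V_0\oplus V'\oplus V_1$ and the subbundles $\cL$, $V'\otimes\cO_Z$, $\cU$, and $\cL_\sigma=\{v-\sigma(v):v\in\cL\}$. By Lemma \ref{lem:constant}, adjoin a constant line $ke\subset We_2$, and then the direct sums $\cL\oplus ke$, $V'\oplus ke$, and $\cU\oplus ke$. So far the configuration scheme is $Z$. We now add two lines $\lambda_1,\lambda_2$ and a plane $\Pi$ in $We_1\oplus We_2$, subject to
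\[\lambda_1\subset\cL\oplus ke,\qquad\lambda_2\subset V'\oplus ke,\qquad\lambda_2\subset\cU\oplus ke,\qquad\lambda_1,\ \lambda_2,\ \cL_\sigma\subset\Pi.\]

Let $\Omega$ be the open subscheme on which $\lambda_1\ne ke$ and $\lambda_2\not\subset V'$. There we can write $\lambda_1=\{v+b(v)e:v\in\cL\}$ with $b\in\cL^\vee$, the line $\lambda_2$ is spanned by $a+e$ with $a\in\mathbb V$, and $\Pi=\lambda_1\oplus\lambda_2$. Comparing components shows that $\cL_\sigma\subset\Pi$ means $\sigma(v)=b(v)a$. Thus
\[\Omega=\{(z,a,b):a\in\mathbb V_z,\ b\in\cL_z^\vee,\ \sigma(z)=a\otimes b\},\]
and $\Gm$ acts with weight $-1$ on $a$ and weight $1$ on $b$. Put $\Omega_1=\{b\ne0\}$ and $\Omega_2=\{a\ne0\}$.

On $\Omega_1$ the equation determines $a$, which automatically lies in $\mathbb V$. So $\Omega_1$ is a $\Gm$-torsor over $Z$. The Koszul relations $a_i\sigma_j=a_j\sigma_i$ hold on $\mathbb V$, so where $a\ne0$ the equation has a unique solution $b$. Hence $\Omega_2$ is the complement of the zero section in $\mathbb V$, a $\Gm$-torsor over $\Bl_YZ$. The intersection $\Omega_1\cap\Omega_2$ is the locus $\sigma\ne0$.

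To each member $U$ we attach a pair $(u_1,u_2)$ with sum $\dim U$. For $\lambda_1$, $\lambda_2$, and $\Pi$ we take $(1,0)$, $(0,1)$, and $(1,1)$. Every other member is the direct sum of its intersections with the $\bL e_i$, which have constant dimensions, and we take these dimensions. On $\Omega$ we then have $\dim(U\cap\bL e_i)\le u_i$ for all members. For $i=1$, equality holds for all members exactly when $b=0$. For $i=2$, it holds for all members exactly when $a=0$. Proposition \ref{prop:main}(2) now follows from Lemma \ref{lem:grid}, applied with $\gamma_i=d_i+\sum_jm_ju_i(U_j)$. \qed

\section{Construction of the universal variation}\label{sec:construction}

\subsection{The sheaves}
Let $m\gg0$, and let $\alpha,\beta,\varphi$ be as in Section \ref{sec:segment}. Put
\[a_0=\alpha\beta+\alpha^2+\beta^2,\quad a_1=\alpha\beta+\alpha^2,\quad a_2=\alpha\beta+\beta^2,\quad a_3=\alpha\beta,\quad a_4=-\alpha\beta.\]
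These integers are strictly decreasing, and each $|a_j|$ is of order $\alpha^2$. They are chosen so that
\begin{equation}\label{eq:key}
\begin{split}
\sum_{j=0}^4a_j\ch(K_j/K_{j+1})&=a_4\ch(E_0)+\sum_{j=1}^4(a_{j-1}-a_j)\ch(\cO_{S_j})\\
&=-\alpha\beta(2-\eta-\pt)+\beta^2\pt+(\alpha^2-\beta^2)f_1\\
&\qquad+\beta^2(f_1+f_2-\pt)+2\alpha\beta\\
&=\theta_{\alpha,\beta}+\alpha\beta\,\pt\ =\ e^{-\eta/2}\theta_{\alpha,\beta}.
\end{split}
\end{equation}

For $r=1$ put $\varepsilon_1=0$. For $r=2$ put $\varepsilon_1=-\varepsilon_2=100\,\widetilde H^9h^3$. With the notation of Lemma \ref{lem:lex}, we define for $1\le i\le r$
\[J^i_0=J(a_0,\varepsilon_i),\qquad J^i_j=J(a_j,0)\quad(1\le j\le3),\qquad J^i_4=J^+(a_4,0).\]
These sheaves increase with $j$, because the $a_j$ decrease strictly. Set
\[E^i:=\sum\nolimits_{j=0}^4K_j\boxtimes J^i_j\ \subset\ E_0\boxtimes\cO(\alpha\beta H)\ \subset\ E_0\boxtimes\cK.\]
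The filtration of $E^i$ induced by the $K_j\boxtimes\cK$ has the factors $(K_j/K_{j+1})\boxtimes J^i_j$. Let $n$ be the number $n_8$ belonging to $J^+(a_4,0)$. By Lemma \ref{lem:lex} and \eqref{eq:key}, on $\widetilde X$ we have
\begin{equation}\label{eq:class}
\ch(E^i_X)=e^{-\eta/2}\bigl(2-\tfrac12\pt-\theta_{\alpha,\beta}\,t\bigr)+\varepsilon_i\,\pt\cdot t^7+n\,e^{-\eta}t^9.
\end{equation}

Let $\kappa$ be two more than the largest of the exponents $n_2,\dots,n_5$ belonging to the sheaves $J^i_j$. By Lemma \ref{lem:lex},
\begin{equation}\label{eq:growth}
\kappa^6=O(\alpha^{384}),\qquad\text{while }n\text{ is of order }\alpha^{512}.
\end{equation}
We regard $e_1$ as the trivial character of $\TT$ and $e_2$ as the character of $(x_2x_4/x_3x_5)^\kappa$, in accordance with Section \ref{sec:quot}. Over $B_{x_1}$ the sheaf $\bigoplus_iE^ie_i$ is graded by the exponent of $x_0$, and its lowest piece is $K_4\otimes x_0^{a_4}R^{(r)}$.

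\begin{definition}[The family of sheaves]
Let $Q$ be an invariant Quot scheme of $R^{(r)}$ of colength $rn$. For $I\in Q$ we put
\[E_I:=\ker\Bigl(\bigoplus\nolimits_{i=1}^rE^ie_i\longrightarrow K_4\boxtimes x_0^{a_4}\bigl(R^{(r)}/I\bigr)\Bigr).\]
\end{definition}

The target is supported on $S\times\{o\}$ and is flat over $Q$. So the $E_I$ form a flat family of $\Gamma$-equivariant torsion-free sheaves on $T$.

Substitution in the form $2uv$ shows that $\frac12(\varphi_*\eta-\eta)$ is an integral combination of $f_1,f_2,\eta$. It is therefore the class of an $\iota$-invariant divisor on $S$, which defines a line bundle $M$ on $X$. We set
\[F_I:=\varphi_*(E_I)_X\otimes M.\]
By \eqref{eq:class} and $\varphi_*\theta_{\alpha,\beta}=f_1$, the topological type of $F_I$ is $r\tau$, where
\begin{equation}\label{eq:tau}
\tau:=e^{-\eta/2}\bigl(2-\tfrac12\pt-f_1t\bigr)=2-\eta-\pt-f_1t.
\end{equation}
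This class depends neither on $m$ nor on $Q$.

\subsection{Deformations and isomorphisms}

\begin{lemma}\label{lem:def}
Let $A$ be a local Artinian $k$-algebra. The family $E_I$ induces a bijection from the set of $A$-points of $Q$ centred at $I$, modulo rescaling the $e_i$ by elements of $1+\fm_A$, to $\Def^\Gamma(E_I)(A)$.
\end{lemma}
\begin{proof}
Over $B_{x_0}$ the sheaf $E_I$ equals $\bigoplus_i(E_0\boxtimes\cO)e_i$. By Lemma \ref{lem:chain}(2) this bundle has no invariant self-extensions, so all its equivariant deformations are trivial. The only $\TT$-invariant functions on $B_{x_0}$ are the constants, and there are no functions of weight $e_2^{\pm1}$. Hence the equivariant automorphisms of the trivial deformation are the rescalings of the $e_i$.

Let $\cE$ be an equivariant deformation of $E_I$ over $A$. A trivialisation over $B_{x_0}$ gives a map
\[\cE\to\bigoplus\nolimits_i(E_0\boxtimes\cK)e_i\otimes A\]
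of $A$-flat sheaves. It is injective modulo $\fm_A$, so it is injective with flat cokernel. It remains to prove that every invariant subsheaf $\cE$ with flat cokernel that lifts $E_I$ comes from a unique $A$-point of $Q$.

Fix a homogeneous coordinate $w$, and decompose the sheaves on $S\times B_w$ according to the weights of $\TT$. The weight of a Laurent monomial is its vector of exponents in $x_0,\dots,x_7$. Each weight component is a quasi-coherent $\iota$-sheaf on $S$. Let $E'$ be the restriction of $E_I$ to $S\times B_w$ if $w\ne x_1$, and the part of this restriction of $x_0$-degree greater than $a_4$ if $w=x_1$.

By Section \ref{sec:monomial}, $E'$ is generated by subsheaves $K_j\otimes\mu e_i$, where $\mu$ is a Laurent monomial in which those of $x_2,\dots,x_5$ that differ from $w$ have exponents less than $\kappa$. At least one of $x_2,x_4$ and at least one of $x_3,x_5$ differs from $w$. So the weight of $\mu e_i$ does not occur in the other summand $\cK e_{i'}$, $i'\ne i$. Let $V$ be the weight space of $\cK(B_w)$ that contains $\mu$. Each of the sheaves $J^i_l$ either contains $V$ or meets it in zero. The component of $E_I$ in this weight is therefore $K_l\otimes V\subset E_0\otimes V$ for some $l\le j$.

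By Lemma \ref{lem:chain}(3) we have $\Hom(K_l\otimes V,(E_0/K_l)\otimes V)^\iota=0$. Induction on the length of $A$ shows that the corresponding component of $\cE$ is the constant lift. Thus $\cE$ contains $E'\otimes A$. Two lifts with flat cokernel, one of which contains the other, are equal. So $\cE$ is constant over $B_w$ for $w\ne x_1$, and over $B_{x_1}$ it is constant in all $x_0$-degrees greater than $a_4$. In the degrees less than $a_4$ it vanishes.

In $x_0$-degree $a_4$, a weight component of $E_I$ has the form $K_4\otimes I_V\subset E_0\otimes V$, where $V$ is a graded piece of $R^{(r)}$ and $I_V=I\cap V$. As $\Hom(K_4,\cO_S)=0$, we have
\[\Hom\bigl(K_4\otimes I_V,(E_0\otimes V)/(K_4\otimes I_V)\bigr)=\Hom(I_V,V/I_V).\]
This is the tangent space to the Grassmannian of $V$, which is smooth. By induction on the length of $A$, every lift is $K_4\otimes I_{V,A}$ for a unique subbundle $I_{V,A}\subset V\otimes A$ lifting $I_V$. Since $\cE$ is a $G$-stable submodule, so is $\bigoplus_VI_{V,A}\subset R^{(r)}\otimes A$. This is the required point of $Q$.
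\end{proof}

The sheaves $E^i$ have the same reflexive hull, which we call $\widehat E$.

\begin{lemma}\label{lem:iso}
If $N\in\Pic^0(C)$ is non-trivial, then $\Hom(\widehat E_X,\widehat E_X\otimes N)=0$. If $F_I\otimes N\cong F_{I'}\otimes N'$ with $N,N'\in\Pic^0(C)$, then $N\cong N'$, and $I'$ is obtained from $I$ by rescaling the $e_i$.
\end{lemma}
\begin{proof}
Over $B_{x_0}$, an endomorphism of $\widehat E$ is multiplication by a function. This function is integral over $\cO_T$, hence regular on $T$ and constant. So $\End_T(\widehat E)=k$, and the K\"unneth formula gives
\[\Hom(\widehat E_X,\widehat E_X\otimes N)=H^0(\cP,N)^\Gamma=H^0(C,N).\]
The reflexive hull of $(E_I)_X$ is $\widehat E_X$ for $r=1$. For $r=2$ it is $\widehat E_X\oplus(\widehat E_X\otimes N_2)$, where $N_2\in\Pic^0(C)$ is induced by $e_2$ and is not torsion. An isomorphism as in the statement extends to the hulls. It cannot interchange the two summands, as this would force $N_2^2\cong\cO$. So $N\cong N'$, and the isomorphism is a scalar on each summand.
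\end{proof}

\begin{proposition}[Components of the moduli space]\label{prop:component}
Let $\Omega\subset Q$ be an open subscheme. Suppose either that $r=1$ and $Z':=\Omega$ is projective, or that $r=2$ and $\Omega$ is a $\Gm$-torsor over a projective scheme $Z'$. Let $s$ be rational, and suppose that $F_I$ is Gieseker-stable with respect to $L(s)$ for all $I\in\Omega$. Then $(I,N)\mapsto F_I\otimes N$ induces an open and closed immersion
\[Z'\times\Pic^0(C)\to\cM_s(r\tau).\]
\end{proposition}
\begin{proof}
The family defines a morphism on $\Omega\times\Pic^0(C)$. For $r=2$ the family is $\Gm$-equivariant, so the morphism descends to $Z'\times\Pic^0(C)$. By Lemma \ref{lem:def}, the completed local ring of $Z'$ at the image of $I$ pro-represents $\Def^\Gamma(E_I)$. Applying $\varphi_*$ and twisting by a line bundle does not change deformation functors. Hence the morphism is \'etale by Lemma \ref{lem:transfer}. It is injective on closed points by Lemma \ref{lem:iso}, so it is an open immersion. Its image is closed because its source is proper.
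\end{proof}

\subsection{The main results}
A projective scheme $Z$ over $k$, together with a regularly embedded closed subscheme, descends to a number field. We may regard the descended schemes as schemes over $\Q$. Their base change to $k$ is a disjoint union of conjugates, one of which is the given pair. In proving the next two theorems we may therefore assume that $Z$ and $Y$ are defined over $\Q$, and that $Z$ is not empty.

\begin{theorem}[Universality of the moduli spaces]\label{thm:spaces}
Let $Z$ be a projective scheme over $k$. For all $m\gg0$, the product $Z\times\Pic^0(C)$ is isomorphic to an open and closed subscheme of $\cM_{s_m}(\tau)$ that consists of slope-stable sheaves.
\end{theorem}
\begin{proof}
Take $r=1$. By \eqref{eq:growth} and Proposition \ref{prop:main}(1), for $m\gg0$ the scheme $Z$ is an invariant Quot scheme of colength $n$. The pull-back of each $F_I$ to $\widetilde X$ is slope-stable by Lemma \ref{lem:stable}. So $F_I$ is slope-stable with respect to $L(s_m)$, and Proposition \ref{prop:component} applies.
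\end{proof}

\begin{theorem}[Universality of wall-crossing]\label{thm:walls}
Let $Z$ be a projective scheme over $k$ and $Y\subset Z$ a regularly embedded closed subscheme. For all $m\gg0$, and all rational $s_-<s_m<s_+$ sufficiently close to $s_m$, there are open and closed immersions
\[\Bl_YZ\times\Pic^0(C)\to\cM_{s_-}(2\tau),\qquad Z\times\Pic^0(C)\to\cM_{s_+}(2\tau),\]
whose images consist of stable sheaves. Over $Z\setminus Y$ they parametrise the same sheaves. The remaining sheaves of either family are unstable for the other polarisation.
\end{theorem}
\begin{proof}
Take $r=2$. The classes $\widetilde H^7$ and $\widetilde H^9$ are represented by projective subbundles, so they have positive degree. The function
\[\lambda(s):=\frac{\varepsilon_1\,\widetilde H^7h^5}{10\,\ell(s)^2\,\widetilde H^9h^3}=\frac{10\,\widetilde H^7h^5}{\ell(s)^2}\]
is continuous and strictly increasing on $[0,s_\infty)$. By \eqref{eq:sm}, its value $\lambda_0:=\lambda(s_m)=\rho^2\widetilde H^7h^5$ is an integer of order $\alpha^4$. In view of \eqref{eq:growth}, for $m\gg0$ we may apply Proposition \ref{prop:main}(2) with
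\[d_1=n+\lambda_0,\qquad d_2=n-\lambda_0.\]

Let $I\in\Omega_1\cup\Omega_2$, and let $s$ be close to $s_m$. By Lemmas \ref{lem:stable} and \ref{lem:iso}, the reflexive hull of $F_I$ is a direct sum of two non-isomorphic slope-stable sheaves of the same slope. Thus $F_I$ is slope-semistable, and its only non-zero proper saturated subsheaves of the same slope are its intersections $F^1_I$ and $F^2_I$ with the two summands. Gieseker-stability is decided by these two subsheaves.

By \eqref{eq:class}, the class $\ch(F^i_I)-\tau$ vanishes in codimension less than nine, and its part of codimension nine is
\[\varepsilon_i\,\pt\cdot\widetilde H^7+(n-c_i(I))\widetilde H^9.\]
Its intersection number with $(\ell(s)+h)^5$ equals
\[10\,\ell(s)^2\,\widetilde H^9h^3\cdot\bigl((-1)^{i-1}\lambda(s)+n-c_i(I)\bigr).\]
If this number is non-zero, it has the sign of the difference of the reduced Hilbert polynomials of $F^i_I$ and $F_I$. Consequently, $F_I$ is stable if
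\[-(c_2(I)-d_2)<\lambda(s)-\lambda_0<c_1(I)-d_1,\]
and it is unstable if one of these two inequalities is strictly reversed.

Choose $s_\pm$ so close to $s_m$ that also $|\lambda(s_\pm)-\lambda_0|<1$. By Proposition \ref{prop:main}(2), the sheaf $F_I$ is stable for $s_+$ if $I\in\Omega_1$, and unstable otherwise. Likewise, it is stable for $s_-$ if $I\in\Omega_2$, and unstable otherwise. We conclude by applying Proposition \ref{prop:component} to $\Omega_1$ and to $\Omega_2$.
\end{proof}

\begin{corollary}[Fixing the determinant]\label{cor:det}
There are a line bundle $D$ on $X$ and a subsequence of $(s_m)$, both independent of $Z$ and $Y$, for which Theorems \ref{thm:spaces} and \ref{thm:walls} hold without the factor $\Pic^0(C)$ when $\cM_s(r\tau)$ is replaced by $\cM_s(r\tau,D^r)$.
\end{corollary}
\begin{proof}
Put $D_m=\det(\varphi_*\widehat E_X\otimes M)$. This line bundle depends only on $m$, and its numerical class is fixed by \eqref{eq:tau}. The torsion subgroup of the N\'eron-Severi group is finite, so along a subsequence all $D_m$ are algebraically equivalent to one line bundle $D$. The family $F_I$ is constant outside a subset of $X$ of codimension at least two. So its determinant is constant, and differs from $D^r$ by an element of $\Pic^0(C)$. On $Z'\times\Pic^0(C)$, the determinant morphism therefore factors through the second projection, and is a translate of an isogeny $\Pic^0(C)\to\Pic^0(X)$. Its fibre over $D^r$ is a non-empty disjoint union of copies $Z'\times\{N\}$ of $Z'$. We choose one of them, using the same $N$ on both sides of the wall.
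\end{proof}

By \cite{AKMW}, a birational map between projective manifolds over $k$ factors into blow-ups and blow-downs of projective manifolds in smooth centres. The corollary stated in the introduction follows by applying Corollary \ref{cor:det} to each factor.

\section{Surfaces and threefolds}\label{sec:low}

For a topological type $\tau$ on a projective manifold $V$, let $\delta(V,\tau)$ be the supremum of the dimensions of non-uniruled varieties that are rationally dominated by an irreducible component of $\cM_L(\tau)$ for some ample $L$. Equivalently, it is the supremum of the dimensions of the maximal rationally connected quotients of these components. Any pair $(V,\tau)$ with the property of Theorem \ref{thm:spaces} has $\delta(V,\tau)=\infty$.

\begin{theorem}[The threshold in rank two]
\begin{enumerate}
\item If $V$ is a surface and $\tau$ has rank two, then $\delta(V,\tau)<\infty$.
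\item On the abelian threefold $V=S\times C$ there is a topological type $\tau$ of rank two with $\delta(V,\tau)=\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We use the classical description of walls, cf.~\cite[Section 4.C]{HL}. Fix an ample class $L'$. The sheaves of type $\tau$ that are slope-semistable with respect to $L'$ are parametrised by one scheme of finite type. Any other $L$-semistable sheaf of type $\tau$ is an extension
\[0\to N_1\otimes\cI_{Z_1}\to E\to N_2\otimes\cI_{Z_2}\to0,\]
where the $N_i$ are line bundles, the $Z_i$ are finite, and $\xi=c_1(N_1)-c_1(N_2)$ satisfies $\xi L'>0\ge\xi L$. By the Hodge index theorem $\xi^2<0$, and
\[\Delta:=4c_2-c_1^2=-\xi^2+4\bigl(\operatorname{length}Z_1+\operatorname{length}Z_2\bigr).\]
For given $L$ only finitely many classes $\xi$ occur, by the local finiteness of walls. The data $(N_1,N_2,Z_1,Z_2)$ vary in schemes of dimension at most $2h^1(\cO_V)+\Delta/2$. After stratifying these schemes, the extensions are parametrised by finitely many vector bundles over them. So every component of $\cM_L(\tau)$ is rationally dominated by a vector bundle, possibly of rank zero, over a variety whose dimension is bounded independently of $L$. A dominant rational map from such a bundle to a non-uniruled variety is constant on the general fibre.

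(2) Let $c_0\in C$. Choose sets $\Theta_1,\dots,\Theta_4\subset C$ that are pairwise disjoint, with $\Theta_j$ consisting of $a_{j-1}-a_j$ points, and put
\[E=\ker\Bigl(E_0\boxtimes\cO(\alpha\beta c_0)\to\bigoplus\nolimits_j\cO_{S_j}\boxtimes\cO_{\Theta_j}\Bigr).\]
Let $t$ now be the class of a point of $C$. By \eqref{eq:key}, a twist $F$ of $\varphi_*E$ has the topological type \eqref{eq:tau}, which is independent of $m$. By Lemma \ref{lem:stable}, $F$ is slope-stable with respect to $\ell(s_m)+6t$.

Call $x\in V$ an \emph{elementary point} of a sheaf if the stalk at $x$ is isomorphic to $\fm_x\oplus\cO_x$. The sheaf $F$ has at least $\beta^2$ of them, coming from $S_1\times\Theta_1$. Elementary points persist in flat families over smooth curves. Indeed, $\Ext^1(\fm_x,\cO_x)=0$ in dimension three, so the inclusion of the stalk in $\cO_x^2$ extends to the family near $x$. The cokernel of the extended map is flat over the curve and has length one in the fibre through $x$. Near $x$ it is thus the structure sheaf of a subscheme that is \'etale over the curve, and this subscheme consists of elementary points.

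Hence the general member $F'$ of an irreducible component through $[F]$ has some number $N\ge\beta^2$ of elementary points, and these define a rational map from the component to $\Sym^NV$. The sheaf $F'$ is the kernel of a surjection $F''\to\bigoplus_{i=1}^Nk(x_i)$, where $F''$ is locally free near the $x_i$. Moving the points and the surjection gives an irreducible family of slope-stable sheaves containing $F'$. For general $F'$ this family stays in the given component, so the rational map is dominant. The variety $\Sym^NV$ has Kodaira dimension zero \cite{AA}, and so is not uniruled. Therefore $\delta(V,\tau)\ge3\beta^2$ for every $m$.
\end{proof}

\end{document}
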